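\documentclass[onecolumn,aps,prl]{revtex4}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pure}[1]{|#1\rangle\langle #1|}
\newcommand{\FCS}{\textsf{FCS}}

\begin{document}

\title{The Entanglement Spectrum of Gapped Spin Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every translation invariant gapped quantum spin chain, the $k$-th eigenvalue of the ground state density matrix of an interval or a half-chain is at most $C\exp(-c\log^2k)$. This is the rate that Okunishi, Hieida, and Akutsu found in integrable models and conjectured to be universal. The chain may be frustrated and strongly coupled, and it may have any finite number of ergodic ground states. It follows that finitely correlated states with a memory of dimension $b$ approximate the ground state locally to within $C\exp(-c\log^2b)$. The rate is optimal: almost every weakly coupled chain satisfies a matching lower bound for infinitely many $b$, and for all large $b$ up to a triple logarithm in the exponent.
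\end{abstract}

\maketitle

In a pure finitely correlated state (\FCS)~\cite{FNW}, a half-infinite chain can be replaced by a memory of finite dimension. Michalakis and Nachtergaele~\cite{MN} showed that this memory accounts for all the entanglement between a spin and a long interval next to it. The ground state of a general gapped chain also has a memory~\cite{Hastings,Matsui}, but one of infinite dimension. Its state is the density matrix of the half-chain, with eigenvalues $\lambda_1\geq\lambda_2\geq\cdots$. The decay of these numbers determines how well \FCS{} describe gapped chains, and it sets the truncation error of the density matrix renormalization group~\cite{White}.

Okunishi, Hieida, and Akutsu~\cite{OHA} used corner transfer matrices to obtain
\begin{equation}
\lambda_k\sim\exp(-\mathrm{const}\cdot\log^2k)\label{eq:OHA}
\end{equation}
for a class of non-critical integrable chains. Supported by numerical calculations, they conjectured that the same law holds without integrability. Conformal field theory predicts this form near a critical point as well~\cite{CL}. As noted in~\cite{OHA}, valence-bond states have only finitely many non-zero $\lambda_k$, so only the upper bound in~(\ref{eq:OHA}) can hold for every chain. We prove that it holds for every translation invariant gapped chain. We also prove the lower bound, up to a triple logarithm, for almost every weakly coupled chain.

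Earlier rigorous bounds come from approximate ground state projectors. The method of Arad, Kitaev, Landau, and Vazirani~\cite{AKLV} gives the power $4/3$ of $\log k$ in place of $2$, and bounds the R\'enyi entropy of order $\alpha$ by $\alpha^{-3}$~\cite{Huang}, in both cases up to logarithmic factors. Kuwahara~\cite{Kuwahara} has recently studied, again up to such factors, the optimal trade-off between rank and error that follows from a gap alone. Our bound on the R\'enyi entropy is $C/\alpha$. To our knowledge, the upper bound in~(\ref{eq:OHA}) was open even for general weakly coupled chains.

The proof uses optimized filters on nested regions, a device taken from the recent proof of the two-dimensional area law~\cite[Sec.~3]{OpenAI}. There the filters are positive powers of density matrices, and the gap keeps the filtered vector close to the ground state. We need negative powers of large total weight, for which the bound on the energy is far above the gap. We control them by spreading the weight over longer and longer distances. The cost of doing so is an entropy, and we show that a gapped chain has very little entropy at low energy. Bounds on low-energy entropy appear as a hypothesis for area laws in~\cite{Masanes,BC}. Here such a bound is derived.

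\section{Setup and main result}

Each site of $\mathbb Z$ carries the algebra $M_d$ of $d\times d$ matrices, and $\A_X$ denotes the observables of a set $X$. For states $\phi,\phi'$ we write $\phi_X$ for the density matrix on a finite set $X$, and $\|\phi-\phi'\|_X=\|\phi_X-\phi'_X\|_1$. The von Neumann entropy is $S$, and logarithms are natural.

Let $h\in M_d\otimes M_d$ be Hermitian, let $h_x$ be its copy on the bond $\{x,x+1\}$, and let $H_\Lambda$ be the sum of the $h_x$ inside an interval $\Lambda$. We add a constant to $h$ so that the minimum of $\phi(h_0)$ over translation invariant states is zero. The minimizers are exactly the translation invariant ground states~\cite{BR}.

\begin{defn}[Gapped interaction]
We call $h$ gapped if its translation invariant ground states are the convex combinations of finitely many distinct states $\omega_1,\dots,\omega_r$, and there is $\gamma>0$ such that, for every $i$ and every local observable $A$,
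\[
\sum_x\omega_i(A^\dagger[h_x,A])\geq\gamma\bigl(\omega_i(A^\dagger A)-|\omega_i(A)|^2\bigr).
\]
\end{defn}

The case $r=1$ includes every chain with a unique gapped ground state, and $r>1$ allows for broken discrete symmetries. Interactions of finite range and periodic ground states are covered by grouping sites. Nothing is assumed about finite chains, or about ground states that are not translation invariant. For the spin-$1$ Heisenberg antiferromagnet, one of the test cases of~\cite{OHA}, see~\cite{Tasaki} concerning this hypothesis.

From now on $\omega$ is one of the $\omega_i$. It is pure, and in its GNS representation $(\Hs,\Omega)$ the Hamiltonian satisfies $H\Omega=0$ and $H\geq\gamma(\one-\pure\Omega)$. A state is \emph{normal} if it is given by a density matrix $\sigma$ on $\Hs$, and its \emph{energy} is then $\Tr\sigma H$. Constants $C,c>0$ depend only on $h$ and may change from line to line. We use two known properties of gapped ground states.

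\emph{Area law and split property}~\cite{Hastings,Matsui}. The entropy of a finite interval in any $\omega_i$ is at most a constant $S_*$. The space $\Hs$ is the tensor product of irreducible representation spaces of $\A_{(-\infty,0]}$ and $\A_{[1,\infty)}$.

\emph{Clustering}~\cite{NS}. If $A\in\A_{(-\infty,0]}$ and $B\in\A_{[n+1,\infty)}$, then
\begin{equation}
|\omega(AB)-\omega(A)\omega(B)|\leq Ce^{-cn}\|A\|\|B\|.\label{eq:cluster}
\end{equation}

Thus $\omega$ has a density matrix $\rho_X$ on every finite or half-infinite interval $X$. Let $\lambda_k(\rho_X)$ be its eigenvalues in decreasing order. For the half-chain we write
\[
\rho=\rho_{[1,\infty)},\qquad\lambda_k=\lambda_k(\rho),\qquad\epsilon(b)=\sum_{k>b}\lambda_k .
\]

\begin{thm}\label{thm:main}
Let $h$ be gapped. For every finite or half-infinite interval $X$, every $0<\alpha\leq1$, and every integer $b\geq1$,
\begin{equation}
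\log\Tr\rho_X^\alpha\leq\frac C\alpha,\qquad\quad\sum_{k>b}\lambda_k(\rho_X)\leq Ce^{-c\log^2b}.\label{eq:main}
\end{equation}
\end{thm}

A translation invariant \FCS{} with memory of dimension $b$ is generated by iterating a channel $M_b\to M_d\otimes M_b$, starting from a stationary state of the memory~\cite{FNW}. We do not require it to be pure.

\begin{cor}\label{cor:fcs}
For every $b$ there is a translation invariant \FCS{} $\omega^{(b)}$ with memory of dimension $b$ such that, for all $n$,
\[
\|\omega-\omega^{(b)}\|_{[1,n]}\leq Cn\,e^{-c\log^2b}.
\]
\end{cor}

\section{Proof of the Theorem}

We first bound the entropy of states of low energy. We then introduce the filters and combine the two. Fix a decomposition $h=\sum_\mu A_\mu\otimes B_\mu$, and put $J=\sum_\mu\|A_\mu\|\|B_\mu\|\geq\|h\|$.

\subsection{Energies of states and of domain walls}

Let $x<y$. The operator $H-\sum_{x\leq z<y}h_z$ generates the dynamics with these bonds removed. That dynamics preserves the two type I factors generated by $\A_{(-\infty,x]}$ and $\A_{[y,\infty)}$, and is trivial on the sites between them. Hence
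\[
H=H_L+\sum_{x\leq z<y}h_z+H_R,
\]
where $H_L$ and $H_R$ are self-adjoint, bounded below, and act on the two outer tensor factors of $\Hs$. If two normal states $\sigma,\sigma'$ agree on $(-\infty,x]$ and also agree on $[y,\infty)$, it follows that
\begin{equation}
\Tr\sigma'H=\Tr\sigma H+\sum_z\bigl(\sigma'(h_z)-\sigma(h_z)\bigr).\label{eq:diff}
\end{equation}
Apply this with $\sigma'=\rho_\Lambda\otimes\Tr_\Lambda\sigma$, where $\Lambda$ is a finite interval. Since $H\geq0$ and $\sigma'(H_\Lambda)=0$, we get
\begin{equation}
\sigma(H_\Lambda)\leq\Tr\sigma H+4J.\label{eq:local}
\end{equation}

Call a state $\nu$ of the whole chain an \emph{$(i,j)$-state} if it agrees with $\omega_i$ on some left half-line and with $\omega_j$ on some right half-line. Put $\En(\nu)=\sum_z\nu(h_z)$, which is a finite sum.

An $(i,i)$-state $\nu$ is normal in the representation of $\omega_i$. Indeed, the GNS representation of $\nu$ restricts on each of the two half-lines to a multiple of the corresponding irreducible representation, so it is a multiple of the GNS representation of $\omega_i$. By~(\ref{eq:diff}), the energy of $\nu$ is $\En(\nu)$.

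The next lemma joins two states at a place where both look like $\omega_i$. It uses recovery channels, which are applied in a related way in~\cite{KB}. We need the theorem of Sutter, Fawzi, and Renner~\cite{SFR}: for any state $\nu_{ABD}$ of finite-dimensional systems there is a channel $\mathcal R$ from $B$ to $AB$ such that
\begin{equation}
\mathcal R(\nu_B)=\nu_{AB},\qquad\|\mathcal R(\nu_{BD})-\nu_{ABD}\|_1\leq2\sqrt{I(A:D|B)},\label{eq:SFR}
\end{equation}
where $I(A:D|B)$ is the conditional mutual information.

\begin{lem}[Joining]\label{lem:join}
Let $\nu$ be a state that agrees with $\omega_i$ on $[1,\infty)$, and let $\delta>0$. For every sufficiently large $\ell$ there is $\zeta>0$ with the following property. If a state $\mu$ satisfies $\|\mu-\omega_i\|_{[1,\ell+1]}\leq\zeta$, then some state $\nu'$ agrees with $\nu$ on $(-\infty,\ell]$, agrees with $\mu$ on $[\ell+1,\infty)$, and has $|\nu'(h_\ell)|\leq\delta$. The same holds with left and right exchanged.
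\end{lem}

\begin{proof}
In the state $\nu$, let $I_\ell$ be the increasing limit of $I([-m,0]:\{\ell+1\}\,|\,[1,\ell])$ as $m\to\infty$. Since $I([-m,0]:[1,n])\leq2S_*$, the chain rule gives $\sum_\ell I_\ell\leq2S_*$. Thus $I_\ell\to0$.

Put $B=[1,\ell]$ and fix $\theta\in(0,1)$. Let $P$ be the support projection of $\nu_B$, and define $\Pi(\xi)=P\xi P+\Tr[(\one-P)\xi]\,\nu_B$. For small $\zeta$ we have $(1-\theta)\Pi(\mu_B)\leq\nu_B$. Therefore
\[
\Pi'(\xi)=(1-\theta)\Pi(\xi)+\bigl(\nu_B-(1-\theta)\Pi(\mu_B)\bigr)\Tr\xi
\]
is a channel on $B$. It maps $\mu_B$ to $\nu_B$, and it maps $\mu_{[1,\ell+1]}$ to within $\zeta+2\theta$ of $\nu_{[1,\ell+1]}$.

Restrict $\mu$ to $[1,\infty)$, apply $\Pi'$, and then apply the channel~(\ref{eq:SFR}) for $A=[-m,0]$ and $D=\{\ell+1\}$. The result agrees with $\nu$ on $[-m,\ell]$ and with $\mu$ on $[\ell+1,\infty)$. Let $\nu'$ be a weak$^*$ limit point as $m\to\infty$. Since $\nu(h_\ell)=0$, we have $|\nu'(h_\ell)|\leq J(2\sqrt{I_\ell}+\zeta+2\theta)$. This is at most $\delta$ for large $\ell$ and small $\theta,\zeta$.
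\end{proof}

We also need to tell the ground states apart. Choose a local Hermitian observable whose expectations in the $\omega_i$ are distinct. By~(\ref{eq:cluster}), the variance of its spatial average tends to zero in each $\omega_i$. Spectral projections of this average give projections $P_1,\dots,P_r$ on $m$ consecutive sites such that
\begin{equation}
\sum_iP_i=\one,\qquad\omega_i(P_i)\to1\quad(m\to\infty).\label{eq:detect}
\end{equation}

\begin{lem}[Domain walls]\label{lem:walls}
There are real numbers $u_1,\dots,u_r$ such that $\En(\nu)+u_i-u_j\geq\gamma/r$ for every $(i,j)$-state $\nu$ with $i\neq j$.
\end{lem}

\begin{proof}
Let $i_0,i_1,\dots,i_k=i_0$ be a cycle with $i_1\neq i_0$, and let $\nu_l$ be an $(i_{l-1},i_l)$-state for $1\leq l\leq k$. Translate these states far apart and join them from left to right by Lemma~\ref{lem:join}. We obtain an $(i_0,i_0)$-state of energy at most $\sum_l\En(\nu_l)+k\delta$ that agrees with $\omega_{i_1}$ on an arbitrarily long interval. By~(\ref{eq:detect}), its overlap with the GNS vector of $\omega_{i_0}$ is arbitrarily small. The gap therefore gives $\sum_l\En(\nu_l)\geq\gamma$.

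For $i\neq j$, let $E_{ij}$ be the infimum of $\En$ over $(i,j)$-states. It is finite by the case $k=2$. Give the directed edge $(i,j)$ the length $E_{ij}-\gamma/r$. A simple cycle has at most $r$ edges, so no cycle has negative length. Take $u_j$ to be the least length of a path from $1$ to $j$. Then $u_j\leq u_i+E_{ij}-\gamma/r$.
\end{proof}

\subsection{Entropy at low energy}

For $e\geq0$, let $s(e)$ be the largest mean entropy $\inf_nS(\phi_{[1,n]})/n$ of a translation invariant state $\phi$ with $\phi(h_0)\leq e$. If $\chi$ is a state on an interval $\Lambda$ of length $n$, and $\chi(H_\Lambda)\leq E$ with $E\geq0$, then
\begin{equation}
S(\chi)\leq n\,s\bigl((E+J)/n\bigr).\label{eq:tile}
\end{equation}
To see this, tile the chain with independent copies of $\chi$ and average over the $n$ translations.

\begin{prop}\label{prop:third}
If $h$ is gapped, then $s(e)\leq Ce^{3/4}$ for all $e>0$.
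\end{prop}

\begin{proof}
We show that there is $K>1$ such that, for each $t\in(0,1)$,
\begin{equation}
s(e)\leq C_t\,e+2t\,s(Ke/t)\qquad\text{for all sufficiently small }e>0.\label{eq:recursion}
\end{equation}
This suffices. Choose $t$ with $2K^{3/4}t^{1/4}=1/2$. Then $f(e)=s(e)e^{-3/4}$ satisfies $f(e)\leq C+\frac12f(Ke/t)$ below some threshold. Above the threshold $f$ is bounded, because $s\leq\log d$. Iteration shows that $f$ is bounded everywhere.

Fix $t$, and put $\delta=t\gamma/(2r)$, $n=\lceil\delta/e\rceil$, and $\Lambda=[1,n]$. Let $\phi$ be a state attaining $s(e)$. The constants $K$ and $C_t$ found below depend only on $h$ and on $(h,t)$, respectively. It is therefore enough to prove~(\ref{eq:recursion}) along a subsequence of any sequence $e\to0$. All limits are taken along such a subsequence, and we may assume that $\phi$ converges weakly$^*$. The limit is a ground state $\sum_iq_i\omega_i$.

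\emph{Cutting out the interval.} Let $m\to\infty$ so slowly that $\|\phi-\sum_iq_i\omega_i\|_{[0,3m]}\to0$. Place projections $P_i$ as in~(\ref{eq:detect}) on $[-2m,-m-1]$, and copies $P'_j$ on $[n+m+1,n+2m]$. Define
\[
\mu_{ij}(A)=\phi(P_iP'_jAP_iP'_j),\qquad p_{ij}=\mu_{ij}(\one).
\]
We may assume that the $p_{ij}$ converge. On $\Lambda$ we have $\sum_{i,j}\mu_{ij}=\phi$. Moreover, $\sum_jp_{ij}\to q_i$ and $\sum_ip_{ij}\to q_j$.

On $\A_{[-m,m]}$ we have $\mu_{ij}\leq\phi(P_i\,\cdot\,)$, and the right side differs from $q_i\omega_i$ by $o(1)$ in norm. Every weak$^*$ limit point of $\mu_{ij}$ is thus dominated by the pure state $\omega_i$, and so is a multiple of it. Hence $\mu_{ij}-p_{ij}\omega_i\to0$ on every fixed neighborhood of the site $0$. In the same way, $\mu_{ij}-p_{ij}\omega_j\to0$ on every neighborhood of fixed size of the site $n$.

If $\lim p_{ij}>0$, apply Lemma~\ref{lem:join} at both ends of $\Lambda$. This gives a state $\nu_{ij}$ that agrees with $\omega_i$ on $(-\infty,0]$, with $\mu_{ij}/p_{ij}$ on $\Lambda$, and with $\omega_j$ on $[n+1,\infty)$. The expectations of $h_0$ and $h_n$ in it tend to zero. If $\lim p_{ij}=0$, let $\nu_{ij}$ be the product of these three restrictions, omitting terms with $p_{ij}=0$. Then $\sum p_{ij}\nu_{ij}=\phi$ on $\Lambda$. Since $\sum p_{ij}(u_i-u_j)\to0$, we eventually have
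\begin{equation}
\sum_{i,j}p_{ij}\bigl(\En(\nu_{ij})+u_i-u_j\bigr)=\phi(H_\Lambda)+o(1)\leq2\delta.\label{eq:budget}
\end{equation}

\emph{Using the gap.} Let $\xi_i$ be the compression of the density matrix of $\nu_{ii}$ to the orthogonal complement of the GNS vector of $\omega_i$. It has energy $\En(\nu_{ii})$ and trace $t_i\leq\En(\nu_{ii})/\gamma$. The pinching inequality gives $\nu_{ii}\leq2[(1-t_i)\omega_i+\xi_i]$. On $\Lambda$, put
\[
\xi=\sum_ip_{ii}\xi_i+\sum_{i\neq j}p_{ij}\nu_{ij},\qquad\bar\phi=\sum_ip_{ii}(1-t_i)\omega_i+\xi.
\]
Then $\bar\phi$ is a state and $\phi_\Lambda\leq2\bar\phi$. By Lemma~\ref{lem:walls} and~(\ref{eq:budget}), $\xi(\one)\leq2\delta r/\gamma=t$. Using~(\ref{eq:local}) for the $\xi_i$, and $\nu_{ij}(H_\Lambda)\leq\En(\nu_{ij})+2J$ for the other terms, we also get
\[
\xi(H_\Lambda)\leq K_0t,\qquad K_0=\gamma/r+4J+\max_{i,j}|u_i-u_j|.
\]
Since $\omega_i(H_\Lambda)=0$, we can move part of the first sum in $\bar\phi$ into $\xi$ and write $\bar\phi=(1-t)\bar\omega+t\chi$. Here $\bar\omega$ is a mixture of the $\omega_i$, and $\chi$ is a state with $\chi(H_\Lambda)\leq K_0$.

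Concavity of the entropy and $\phi_\Lambda\leq2\bar\phi$ give $S(\phi_\Lambda)\leq2S(\bar\phi)$. The upper bound on the entropy of a mixture and~(\ref{eq:tile}) now yield
\[
n\,s(e)\leq S(\phi_\Lambda)\leq2\bigl(\log(2r)+S_*\bigr)+2tn\,s\bigl((K_0+J)/n\bigr).
\]
As $1/n\leq e/\delta$, this is~(\ref{eq:recursion}) with $K=2r(K_0+J)/\gamma$.
\end{proof}

We use the proposition through a bound on conditional entropies $S(Y|Z)=S(Y\cup Z)-S(Z)$. The proof follows the method of Alicki, Fannes, and Winter~\cite{AFW}.

\begin{lem}\label{lem:cond}
Let $Y$ be a union of two disjoint intervals, each of length at most $m$, and let $Z$ be a finite set disjoint from $Y$. If a unit vector $\psi\in\Hs$ has energy at most $E>0$, then
\[
|S(Y|Z)_\psi-S(Y|Z)_\Omega|\leq Cm^{1/4}\bigl(E^{3/4}+E^{1/3}\bigr).
\]
\end{lem}

\begin{proof}
By~(\ref{eq:local}), (\ref{eq:tile}), Proposition~\ref{prop:third}, and subadditivity, every normal state $\sigma$ satisfies
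\begin{equation}
|S(Y|Z)_\sigma|\leq S(Y)_\sigma\leq Cm^{1/4}(1+\Tr\sigma H)^{3/4}.\label{eq:SY}
\end{equation}
This proves the lemma when $E\geq\gamma$.

Otherwise put $\zeta=\sqrt{E/\gamma}<1$. Up to a phase, $\psi=\beta\Omega+\zeta\chi$ with $0\leq\beta\leq1$, $\chi\perp\Omega$, and $\langle\chi|H|\chi\rangle\leq\gamma$. The gap gives $\|\chi\|\leq1$. We have $\pure\psi-\pure\Omega=T_+-T_-$, where
\[
T_+=\tfrac{\beta\zeta}2\pure{\Omega+\chi}+\zeta^2\pure\chi,\qquad T_-=\tfrac{\beta\zeta}2\pure{\Omega-\chi}+\zeta^2\|\chi\|^2\pure\Omega.
\]
These operators have equal traces, at most $2\zeta$, and energies at most $2\zeta\gamma$. Adding the same multiple of $\pure\Omega$ to both, we obtain states $\tau_\pm$ of energy at most $\gamma$ such that
\[
\frac{\pure\psi+2\zeta\tau_-}{1+2\zeta}=\frac{\pure\Omega+2\zeta\tau_+}{1+2\zeta}.
\]
The conditional entropy of a mixture of two states is at least the average of their conditional entropies, and exceeds it by at most the binary entropy of the weights. Here that binary entropy is at most $C\zeta^{2/3}$. Applying~(\ref{eq:SY}) to $\tau_\pm$ bounds the required difference by $C\zeta m^{1/4}+C\zeta^{2/3}\leq Cm^{1/4}E^{1/3}$.
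\end{proof}

\subsection{Filters}

Let $X=[1,n]$ and $X_j=[1+j,n-j]$, and put $D_j=d^{|X_j|}$. For large $j$ the interval $X_j$ is empty and $D_j=1$. Fix an integer $M$ and a regularization parameter $\eta>0$. Given weights $a=(a_0,\dots,a_{M-1})\in[0,\frac12]^M$ and invertible density matrices $\sigma_j$ on $X_j$, define
\[
L_j=\sigma_j^{-a_j},\qquad L=L_0L_1\cdots L_{M-1},\qquad\psi=L\Omega/\|L\Omega\|,
\]
and let $\psi_j$ be the density matrix of $\psi$ on $X_j$. Set
\[
\Phi(a,\sigma)=\log\|L\Omega\|-\eta\sum_ja_j\log\det\sigma_j,\qquad F(a)=\inf_\sigma\Phi(a,\sigma).
\]
The stationarity argument and the energy estimate in the next lemma adapt those of~\cite[Sec.~3]{OpenAI} to negative powers.

\begin{lem}[Optimal filters]\label{lem:filter}
For every $a$, the infimum is attained at a point where
\begin{equation}
\sigma_j=\frac{\psi_j+\eta\one}{1+\eta D_j}\quad\text{for all }j,\qquad\quad\langle\psi|H|\psi\rangle\leq8J\sum_ja_j^2.\label{eq:opt}
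\end{equation}
Along any line segment $a(t)$, the function $F$ is Lipschitz, and for almost every $t$ this minimizer satisfies
\begin{equation}
\frac{dF}{dt}=\sum_j\frac{da_j}{dt}\,(1+\eta D_j)\,S(\sigma_j).\label{eq:deriv}
\end{equation}
\end{lem}

\begin{proof}
We have $\|L\Omega\|\geq1$ because $\|L^{-1}\|\leq1$. Each $-\log\det\sigma_j$ is non-negative and diverges as $\sigma_j$ becomes singular. Hence a minimizer exists. If $a_j=0$, then $\sigma_j$ plays no role and we define it by~(\ref{eq:opt}).

\emph{Stationarity.} If $L_i$ commutes with $\psi_i$ for all $i\leq j$, then for $O\in\A_{X_j}$,
\begin{equation}
\langle\psi|L_0\cdots L_j\,O\,L_j^{-1}\cdots L_0^{-1}|\psi\rangle=\langle\psi|O|\psi\rangle.\label{eq:peel}
\end{equation}
Indeed, $L_i$ conjugates an element of $\A_{X_i}$, so cyclicity of the trace removes the conjugations one at a time, starting from $L_0$.

Suppose that commutation is known for all $i<j$, and that $a_j>0$. By~(\ref{eq:peel}), a variation $\dot L_j$ changes $\log\|L\Omega\|$ at the rate
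\begin{equation}
\operatorname{Re}\Tr\bigl(\psi_j\dot L_jL_j^{-1}\bigr).\label{eq:var}
\end{equation}
Conjugate $\sigma_j$ by $e^{itA}$ with $A$ Hermitian. Stationarity gives $\operatorname{Im}\Tr(L_j^{-1}\psi_jL_jA)=0$ for all such $A$. Thus $L_j^{-1}\psi_jL_j$ is Hermitian, so $\psi_j$ commutes with $L_j^2$ and hence with $\sigma_j$. This proves commutation for all $j$ by induction.

Next replace $\sigma_j$ by $\sigma_je^{tA}/\Tr(\sigma_je^{tA})$, where $A$ is Hermitian and commutes with $\sigma_j$. Stationarity now gives
\[
\Tr\bigl[\bigl(\psi_j+\eta\one-(1+\eta D_j)\sigma_j\bigr)A\bigr]=0.
\]
Taking $A=\psi_j+\eta\one-(1+\eta D_j)\sigma_j$ proves the first part of~(\ref{eq:opt}).

\emph{Energy.} Since $H\Omega=0$ and $L$ is local,
\[
\langle\psi|H|\psi\rangle=\sum_{x=0}^n\operatorname{Re}\langle\psi|h_x-Lh_xL^{-1}|\psi\rangle.
\]
A bond contained in every non-empty $X_j$ contributes zero, by~(\ref{eq:peel}). Every other bond in the sum crosses the boundary of exactly one $X_j$. It is disjoint from $X_{j+1}$ and, if $j\geq1$, contained in $X_{j-1}$. By~(\ref{eq:peel}), we may replace $L$ by $L_j$ in its contribution.

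Take a Schmidt decomposition $\psi=\sum_k\sqrt{p_k}\,|k\rangle\otimes|k'\rangle$ across $X_j$. The corresponding eigenvalues of $\sigma_j$ are proportional to $p_k+\eta$. The contribution of the bond is therefore at most
\[
\sum_{k,l}\sqrt{p_kp_l}\,\Bigl[\cosh\Bigl(a_j\log\frac{p_k+\eta}{p_l+\eta}\Bigr)-1\Bigr]\,|\langle kk'|h_x|ll'\rangle|.
\]
Removing $\eta$ can only increase this expression. For $a_j\leq\frac12$, comparison of power series gives $\cosh(a_jy)-1\leq4a_j^2(\cosh(y/2)-1)$. The coefficient of $|\langle kk'|h_x|ll'\rangle|$ is thus at most $2a_j^2(\sqrt{p_k}-\sqrt{p_l})^2\leq2a_j^2(p_k+p_l)$. By the decomposition of $h$ and the Cauchy--Schwarz inequality, every row sum and column sum of $|\langle kk'|h_x|ll'\rangle|$ is at most $J$. So the bond contributes at most $4Ja_j^2$. Each $X_j$ has at most two boundary bonds, which proves the second part of~(\ref{eq:opt}).

\emph{Derivative.} By~(\ref{eq:opt}), the minimum may be taken over the fixed compact set where $\sigma_j\geq\eta\one/(1+\eta D_j)$ for all $j$. The function $\Phi$ is smooth there, so $F$ is Lipschitz. For a minimizer $\sigma$ at $a(t)$ we have $F(a(t'))\leq\Phi(a(t'),\sigma)$, with equality at $t'=t$. The two derivatives at $t$ therefore agree whenever the first exists. By~(\ref{eq:var}),
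\[
\partial\Phi/\partial a_j=-\Tr(\psi_j+\eta\one)\log\sigma_j=(1+\eta D_j)S(\sigma_j).\qedhere
\]
\end{proof}

\subsection{Spreading the weight}

Let $0<\alpha\leq\frac12$, and define $W\geq\frac12$ by $1/(2\alpha)=W+\frac12$. Put $m_0=\lceil2W\rceil$ and $M=2^Nm_0$, where $N$ is a positive integer. For $m_0\leq m\leq M$, let $a^{(m)}$ have its first $m$ entries equal to $W/m$ and the rest zero.

For any choice of filters, $\rho_X=\|L\Omega\|^2\,L^{-1}\psi_0(L^{-1})^\dagger$. As an operator on the spins of $X$, the matrix $\sigma_j$ has trace at most $d^{2j}$. H\"older's inequality for Schatten quasi-norms holds for all positive exponents. With $a=a^{(m_0)}$ it gives
\[
(\Tr\rho_X^\alpha)^{1/(2\alpha)}=\|L\Omega\|\,\|L^{-1}\psi_0^{1/2}\|_{2\alpha}\leq\|L\Omega\|\prod_{j<m_0}\|\sigma_j^{a_j}\otimes\one\|_{1/a_j}\leq\|L\Omega\|\,d^{Wm_0}.
\]
Since $\log\|L\Omega\|\leq\Phi$, we obtain
\begin{equation}
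\frac1{2\alpha}\log\Tr\rho_X^\alpha\leq F(a^{(m_0)})+Wm_0\log d.\label{eq:holder}
\end{equation}

It remains to bound $F(a^{(m_0)})$ by $CW^2$. Define
\[
G(a)=F(a)-\sum_ja_jS(\rho_{X_j}),
\]
and consider the segment from $a^{(m)}$ to $a^{(2m)}$, parametrized by $t\in[0,1]$. For each $j<m$, it transfers weight from $X_j$ to $X_{j+m}$ at the rate $W/(2m)$. Put $Y_j=X_j\setminus X_{j+m}$. By~(\ref{eq:opt}) and~(\ref{eq:deriv}),
\[
-\frac{dG}{dt}=\frac W{2m}\sum_{j<m}\bigl[S(Y_j|X_{j+m})_\psi-S(Y_j|X_{j+m})_\Omega\bigr]+o(1).
\]
Here and below, $o(1)$ tends to zero as $\eta\to0$ with $n,W,M$ fixed, uniformly in $t$.

On this segment $\sum_ja_j^2\leq W^2/m$, so $\psi$ has energy at most $8JW^2/m$. Each $Y_j$ is a union of two intervals of length at most $m$. Lemma~\ref{lem:cond} therefore gives
\begin{equation}
G(a^{(m)})-G(a^{(2m)})\leq CW\bigl(W^{3/2}m^{-1/2}+W^{2/3}m^{-1/12}\bigr)+o(1).\label{eq:step}
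\end{equation}
We sum over $m=m_0,2m_0,\dots,M/2$. Both series are geometric and $m_0\geq2W\geq1$, so the total is at most $CW^2+o(1)$, with $C$ independent of $n$ and $M$.

At the last scale, maximally mixed $\sigma_j$ give
\[
G(a^{(M)})\leq F(a^{(M)})\leq(1+\eta d^n)\,\frac WM\,n^2\log d.
\]
Finally, $F(a^{(m_0)})\leq G(a^{(m_0)})+WS_*$. Insert these bounds in~(\ref{eq:holder}), let $\eta\to0$, and then let $N\to\infty$. Since $W\leq1/(2\alpha)$, the result is
\[
\log\Tr\rho_X^\alpha\leq2\alpha\,CW^2\leq C/\alpha.
\]
The range $\frac12<\alpha\leq1$ follows by monotonicity in $\alpha$. This proves the first inequality of the theorem for finite intervals.

To treat half-chains, note that $\rho_{[1,n]}$ has the same non-zero spectrum as the density matrix of $(-\infty,0]\cup[n+1,\infty)$. Each of these two half-chains has eigenvalues $\lambda_k$, with eigenvectors $x_k$ and $y_k$, say. Compress the joint density matrix to the span of $x_1\otimes y_1,\dots,x_1\otimes y_k$. By Kaplansky's density theorem,~(\ref{eq:cluster}) extends to all bounded operators on the two half-chains. The entries of the compression are thus within $Ce^{-cn}$ of those of $\lambda_1\operatorname{diag}(\lambda_1,\dots,\lambda_k)$. The min-max principle gives
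\begin{equation}
\lambda_k(\rho_{[1,n]})\geq\lambda_1\lambda_k-Cke^{-cn}.\label{eq:half}
\end{equation}
Letting $n\to\infty$ and using Fatou's lemma, we get $\Tr\rho^\alpha\leq\lambda_1^{-1}e^{C/\alpha}$, as required.

For the second inequality, put $Z=\Tr\rho_X^\alpha$ with $\alpha\leq\frac12$. Then $\lambda_b(\rho_X)\leq(Z/b)^{1/\alpha}$, so
\[
\sum_{k>b}\lambda_k(\rho_X)\leq\lambda_b(\rho_X)^{1-\alpha}Z\leq\exp\Bigl(\frac C{\alpha^2}-\frac{\log b}{2\alpha}\Bigr).
\]
For large $b$, the choice $\alpha=4C/\log b$ gives $\exp(-\log^2b/(16C))$. The remaining values of $b$ are absorbed in the prefactor. Theorem~\ref{thm:main} is proved. \qed

\begin{proof}[Proof of Corollary~\ref{cor:fcs}]
Let $\mathcal K$ be the Hilbert space of $[1,\infty)$. Splitting off the first site and translating the rest defines a unitary $U:\mathcal K\to\mathbb C^d\otimes\mathcal K$. Iterating it on $\rho$ generates $\omega$, and the channel $T(\xi)=\Tr_{\mathbb C^d}U\xi U^\dagger$ fixes $\rho$.

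Let $P$ project onto the first $b$ eigenvectors of $\rho$. We may assume that $\epsilon=\epsilon(b)\leq\frac12$. Let $\tau$ be the normalization of $PT((\one-P)\rho)P$, or any state on $P\mathcal K$ if this operator vanishes. Define a channel with memory $P\mathcal K$ by
\[
\mathcal N(\xi)=(\one\otimes P)U\xi U^\dagger(\one\otimes P)+\Tr[(\one-P)T(\xi)]\;\frac\one d\otimes\tau.
\]
From $T(\rho)=\rho$ we get $\Tr[(\one-P)T(P\rho)]=\Tr[PT((\one-P)\rho)]\leq\epsilon$. It follows that $P\rho/(1-\epsilon)$ is stationary for $\mathcal N$, and this pair defines $\omega^{(b)}$.

On any state with this marginal on the memory, the second term of $\mathcal N$ has weight at most $2\epsilon$. By the gentle measurement inequality, $\mathcal N$ and conjugation by $U$ then differ by at most $3\sqrt{2\epsilon}$ in trace norm. Replacing the $n$ channels one at a time, starting from the last, gives $\|\omega-\omega^{(b)}\|_{[1,n]}\leq3n\sqrt{2\epsilon}+2\epsilon$. Now apply Theorem~\ref{thm:main}.
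\end{proof}

\subsection{A lower bound for almost every interaction}

Integrable chains show that Theorem~\ref{thm:main} cannot be improved in general. \emph{Could the decay be faster for a typical non-integrable chain?} At weak coupling we can show that it is not. Let $d\geq2$, $Q=\one-\pure0$, and $h=Q\otimes\one+v$, up to an additive constant. The constants below depend only on $d$.

\begin{thm}\label{thm:lower}
There is $\kappa>0$ such that $h$ is gapped, with $r=1$, for all Hermitian $v$ with $\|v\|\leq\kappa$. If $v$ is drawn uniformly from this ball, then for all $b\geq2$ and $t>0$,
\begin{equation}
\operatorname{Prob}\bigl[\epsilon(b)<e^{-t\log^2b}\bigr]\leq Ce^{-ct}.\label{eq:prob}
\end{equation}
For almost every $v$, we have $\epsilon(b)\geq\exp(-C\log^2b\,\log\log\log b)$ for all large $b$, and
\[
0<\liminf_{b\to\infty}\frac{\log(1/\epsilon(b))}{\log^2b}<\infty.
\]
\end{thm}

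\begin{proof}
The idea is to carry a lower bound from the Ising chain to almost every other chain by analyticity.

For small Hermitian $v$, Yarotsky~\cite{Yarotsky} proved that the ground state is unique and gapped. It is obtained from the Hamiltonians $H'$ of finite rings as the limit of
\begin{equation}
\frac{\langle\mathbf0|e^{-N\beta H'}Ae^{-N\beta H'}|\mathbf0\rangle}{\langle\mathbf0|e^{-2N\beta H'}|\mathbf0\rangle}.\label{eq:ratio}
\end{equation}
Here $|\mathbf0\rangle=|0\cdots0\rangle$, the number $\beta>0$ is fixed, and first $N$ and then the length of the ring tend to infinity.

\emph{Analyticity.} For small $\kappa$, the matrix $\rho_{[1,n]}$ extends holomorphically to all complex $v$ with $\|v\|<12\kappa$, with $\|\rho_{[1,n]}\|_1\leq C^n$. We recall how this follows from the cluster expansion used in~\cite{Yarotsky}.

Group the Dyson series of $e^{-\beta H'}$ according to the set of bonds at which $v$ occurs. A set of $l$ bonds contributes an operator of norm at most $(e^{\beta\|v\|}-1)^l$. On the remaining sites expand $e^{-\beta Q}=\pure0+e^{-\beta}Q$. This gives
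\[
e^{-\beta H'}=\sum_YK_Y\otimes\pure{\mathbf0}_{Y^c},\qquad\|K_Y\|\leq\theta^{|Y|},\qquad\theta=2\max\bigl\{e^{-\beta},(e^{\beta\|v\|}-1)^{1/2}\bigr\}.
\]
Each $K_Y$ is holomorphic in $v$ and factorizes over the connected components of $Y$. We make $\theta$ small by choosing first $\beta$ and then $\kappa$.

The denominator of~(\ref{eq:ratio}) is now a polymer partition function. Its polymers are connected sets $\Gamma$ of space-time points, with weights at most $\theta^{|\Gamma|}$ in absolute value. For small $\theta$, the Koteck\'y--Preiss theorem~\cite{KP} shows that it does not vanish, and that forbidding the polymers which meet a given set of $l$ points multiplies it by at most $e^l$ in absolute value.

In the numerator, take $A\in\A_{[1,n]}$, and let $\Gamma$ be the union of the components that meet the $2n$ points next to the insertion of $A$. Together with $A$, it has weight at most $\|A\|\theta^{|\Gamma|}$. The other polymers must avoid a set of at most $2n+5|\Gamma|$ points. Hence~(\ref{eq:ratio}) is holomorphic and bounded by $\|A\|e^{2n}\sum_\Gamma(e^5\theta)^{|\Gamma|}\leq C^n\|A\|$. Montel's theorem gives the claimed extension.

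\emph{The Ising point.} Let $v_0=-\kappa\,\Sigma\otimes\Sigma$, where $\Sigma=|0\rangle\langle1|+|1\rangle\langle0|$. By~(\ref{eq:ratio}), its ground state is that of the transverse-field Ising chain in the disordered phase. The non-zero spectrum of $\rho$ is known~\cite{PKL,FIKT}: up to normalization it is that of $\bigotimes_{j\geq1}\operatorname{diag}(1,q^{2j-1})$ for some $0<q<1$. In particular, $\lambda_{2^j}\geq\lambda_1q^{j^2}$.

Put $k=2b^2$ and $n=\lceil C_1\log^2b\rceil$. If $C_1$ is large enough,~(\ref{eq:half}) gives $\lambda_k(\rho_{[1,n]})\geq e^{-C\log^2b}$ at $v_0$. Let $f(v)$ be the $k$-th elementary symmetric function of the eigenvalues of $\rho_{[1,n]}$. It is a polynomial in the matrix entries, hence holomorphic in $v$. With $R=C_2k\log^2b$ and $C_2$ large enough,
\[
|f(v)|\leq e^{R}\quad(\|v\|<12\kappa),\qquad f(v_0)\geq e^{-R}.
\]

\emph{Small values of $f$.} We use Cartan's estimate~\cite[Lecture~11]{Levin}. Let $g$ be holomorphic on $|z|\leq2ea$, with $g(0)=1$ and $|g|\leq e^{2R}$. For small $\delta>0$, it states that $\log|g(z)|\geq-2R\log(15e^3/\delta)$ on $|z|\leq a$, outside disks whose radii sum to at most $\delta a$.

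Apply this with $a=2\kappa$ to $g(z)=f(v_0+zu)/f(v_0)$, for each Hermitian $u$ of norm one. Integration in polar coordinates around $v_0$ gives
\[
\operatorname{Prob}\bigl[f(v)<e^{-tR}\bigr]\leq Ce^{-ct}.
\]

For Hermitian $v$ all eigenvalues lie in $[0,1]$, so $f(v)\leq d^{nk}\lambda_{b^2+1}(\rho_{[1,n]})^{k/2}$. Projecting each of the two half-chains outside $[1,n]$ onto its first $b$ eigenvectors discards weight at most $2\epsilon(b)$. Hence $\lambda_{b^2+1}(\rho_{[1,n]})\leq2\epsilon(b)$. Combining these inequalities proves~(\ref{eq:prob}).

The bound for all large $b$ follows from the Borel--Cantelli lemma with $b_j=2^{2^j}$ and $t_j=(2/c)\log j$, because $\epsilon(b)$ is non-increasing. By~(\ref{eq:prob}), the expectation of $\log(1/\epsilon(b))/\log^2b$ is bounded. Its lower limit is therefore almost surely finite, by Fatou's lemma. It is positive by Theorem~\ref{thm:main}.
\end{proof}

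\section{Discussion}

Theorem~\ref{thm:main} bounds the density of states of the entanglement Hamiltonian $-\log\rho$. Optimizing over $\alpha$ shows that it has at most $e^{C\sqrt E}$ levels below $E\geq1$. This is the order of growth in a conformal field theory on a finite interval, although the chain is gapped and need not be close to a critical point.

By Corollary~\ref{cor:fcs}, a memory of dimension $\exp\bigl(O(\sqrt{\log(n/\delta)})\bigr)$ suffices to reproduce $n$ consecutive spins of the ground state to accuracy $\delta$. In particular, the best energy per site among \FCS{} with memory of dimension $b$ is within $Ce^{-c\log^2b}$ of the true value.

Two questions from the picture of~\cite{OHA} remain open. First, we have not shown that $\log(1/\lambda_k)/\log^2k$ converges. Our constants are also not explicit, because Proposition~\ref{prop:third} uses compactness. Second, our lower bound covers only almost every weakly coupled chain. It would be interesting to know whether a gapped ground state whose spectrum decays faster than~(\ref{eq:OHA}), for every value of the constant, must be finitely correlated.

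\end{document}
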